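\documentclass[oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Hy}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\fh}{\mathfrak h}
\newcommand{\Gmot}{G_{\mathrm{mot}}}
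\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\drop}{drop}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PGSp}{PGSp}

\begin{document}
\title[Rational forms of classical groups]{Rational forms of classical groups as motivic Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Serre asked which reductive groups over $\Q$ are motivic Galois groups. We answer this question for the $\Q$-simple adjoint groups of type $B$ whose rank is large in terms of their anisotropic kernel. Let $q$ be a quadratic form of odd dimension over a number field $F$, to which sufficiently many hyperbolic planes have been added. We show that $\Res_{F/\Q}\SO(q)$ is the motivic Galois group of a motive over a number field if and only if $F$ is totally real, and of a motive over $\Q$ if and only if, in addition, the signatures of $q$ agree up to sign. We prove the same for hermitian forms of odd rank over CM fields and definite quaternion algebras, and we realize $\Res_{F/\Q}\PGSp_{2m}$ over $\Q$ for every totally real $F$ and all large $m$. The proof rests on a local system on a curve whose cohomology has its Witt class concentrated at a single point.
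\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a pure motive, in the sense of Andr\'e \cite{And96}, over a number field $k\subseteq\C$. Its motivic Galois group $\Gmot(M)$ is a reductive group over $\Q$ acting on the Betti realization $M_B$. We say that a $\Q$-group is \emph{motivic over $k$} if it is isomorphic to $\Gmot(M)$ for some such $M$. Serre \cite[\S8]{Ser94} asked which groups arise in this way. Hodge theory gives a necessary condition. By Green, Griffiths and Kerr \cite{GGK12} and Patrikis \cite{Pat16a}, a $\Q$-simple adjoint group is the Mumford--Tate group of a polarizable Hodge structure if and only if it has a compact maximal torus over $\R$. Patrikis raises the possibility that his classification is also the answer for motives over $\C$.

Most work on Serre's question concerns the group over an algebraically closed field, often in an $\ell$-adic version (see \cite{DR10}, \cite{Yun14}, \cite{Pat16b}, \cite{BCE19}, \cite{Tan20}). Much less is known about rational forms. Abelian varieties realize, over suitable number fields, the adjoint unitary groups over CM fields and the split symplectic groups over totally real fields. They realize an odd orthogonal group only if it is compact or of signature $(n,2)$ at every real place \cite{Shi63}, \cite{Del79}. Hypergeometric and other rigid local systems give further signatures \cite{BH89}, \cite{Kat96}, but their coefficient fields are abelian over $\Q$ and one does not choose their invariant forms. Over $\Q$, even prescribing the coefficient field is a problem. Covers of curves again give abelian fields \cite{Ell01}, the Hecke field of a modular form cannot be chosen, and induction or tensor induction from a larger base field makes the group disconnected.

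In this article we prescribe both the field and the form, at the cost of adding hyperbolic planes. Write $\Hy$ for the hyperbolic plane and $\sgn_v$ for the signature at a real place $v$.

\begin{theorem*}
Let $F$ be a totally real field. Let $D$ be $F$, a CM quadratic extension of $F$, or a totally definite quaternion algebra over $F$, and let $h$ be a non-degenerate hermitian form of odd rank over $D$. Let $G_m$ be the adjoint group of the isometry group of $h\perp\Hy^m$, regarded as a group over $\Q$. For all sufficiently large $m$:
\begin{enumerate}[i)]
\item $G_m$ is motivic over some number field.
\item $G_m$ is motivic over $\Q$ if and only if $|\sgn_v(h)|$ is the same for all real places $v$ of $F$.
\item $\Res_{F/\Q}\PGSp_{2m}$ is motivic over $\Q$.
\end{enumerate}
\end{theorem*}

Every $\Q$-simple adjoint group of type $B$ is $\Res_{F/\Q}\SO(q)$ for some number field $F$ and some quadratic form $q$ of odd dimension, and it can be motivic only if $F$ is totally real. Thus the case $D=F$ settles Serre's question for all but finitely many groups of type $B$ with any given field $F$ and anisotropic kernel. In this range the Hodge-theoretic condition is sufficient over number fields, but not over $\Q$. Part $i)$ for a CM field is classical, as recalled above; to our knowledge the other statements are new. We do not answer Serre's question in full. The lower bound on $m$ depends on $F$ and $h$, and we do not treat skew-hermitian forms over definite quaternion algebras, or quaternion algebras ramified at only some of the real places.

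The proof occupies \S\ref{section: hermitian} to \S\ref{section: motives}. In \S\ref{section: hermitian} we establish the necessary conditions and put $h$ in a convenient shape.

Our motives are parabolic cohomology groups of local systems on a curve. The Witt class of such a group has a global part, which for signatures is the characteristic class in Meyer's formula \cite{Mey72}. We have no control over it, since our curve is a general curve in a Shimura variety. The main point of the article, in \S\ref{section: witt}, is that this part disappears after tensoring with an orthogonal local system whose fibre is hyperbolic. If that local system has a reflection as its monodromy at one singular point, what remains is the contribution of this point alone (Proposition \ref{prop: witt}).

In \S\ref{section: monodromy} we show that the family of quadratic twists of an irreducible local system has large monodromy. Results of this kind are due to Katz \cite{Kat02} and Hall \cite{Hal08}. We give a proof because we need coefficients in a division algebra, and all its complex embeddings at once. In \S\ref{section: family} we construct an abelian scheme over a curve whose local contribution at a rational point is the given form $h$. These pieces are assembled in \S\ref{section: motives}. There we prove a statement for an arbitrary division algebra with a positive involution (Theorem \ref{theorem: motives}), which also covers quadratic forms of even dimension.

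\textbf{Notation and terminology.} Number fields are subfields of $\C$. A local system on a surface, or on a complex curve, is allowed finitely many singular points, where it is not defined. By an orthogonal (resp.\ symplectic) local system we mean one of $\Q$-vector spaces with a non-degenerate symmetric (resp.\ alternating) form. For a rational function $f$ on a curve, $\chi_f$ is the rank one local system defined by $\sqrt f$. We write $E_\lambda$ for the Legendre curve $y^2=x(x-1)(x-\lambda)$. Its local monodromies at $\lambda=0$ and $\lambda=1$ are unipotent and generate a Zariski dense subgroup of $\SL_2$.

\section{Hermitian spaces}\label{section: hermitian}

From now on $D$ is a finite-dimensional division algebra over $\Q$ with a positive involution $*$. For $\epsilon=\pm1$, an \emph{$\epsilon$-hermitian space} is a left $D$-vector space $V$ of finite rank with a non-degenerate $\epsilon$-symmetric $\Q$-bilinear form $h$ such that $h(dx,y)=h(x,d^*y)$. By taking traces, this is equivalent to the usual notion with $D$-valued forms. We say \emph{hermitian} if $\epsilon=1$ and \emph{skew-hermitian} if $\epsilon=-1$.

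We write $[h]$ for the Witt class. Recall that a space is determined by its Witt class and its rank, and that if $A\subseteq V$ is a $D$-subspace with $A^\perp\subseteq A$, then $A/A^\perp$ has the same class as $V$. In particular, the tensor product of $V$ with a symplectic $\Q$-vector space, or with a hyperbolic quadratic one, has class zero.

Let $\Un(h)$ be the $\Q$-group of $D$-linear isometries, and let $\SU(h)$ be the derived group of its identity component. We have
$$
\End_D(V)\otimes\C=\prod_\sigma\End(V_\sigma),
$$
where $\sigma$ runs over the complex embeddings of the center of $D$, and $V_\sigma$ is the simple module of the corresponding factor. If $*$ is trivial on the center, then $\SU(h)_\C$ is the product of the groups $\SO(V_\sigma)$, or of the groups $\Sp(V_\sigma)$. Otherwise $V_{\overline\sigma}$ is dual to $V_\sigma$, and $\SU(h)_\C$ has one factor $\SL(V_\sigma)$ for each pair $\{\sigma,\overline\sigma\}$.

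\begin{definition}
A hermitian space is \emph{admissible} if it is nonzero and is given with a decomposition
$$
h=h_+\perp(-h_-)\perp h'\perp h',
$$
where $h_+$ and $h_-$ are positive definite and $h'$ is arbitrary. We denote by $r_+$, $r_-$ and $r'$ the ranks of $h_+$, $h_-$ and $h'$.
\end{definition}

\begin{lemma}\label{lemma: admissible}
Let $F$ and $D$ be as in the Main Theorem, and let $h$ be a nonzero hermitian space whose signatures $\sgn_v(h)$ are all congruent modulo $4$. Then $h$ is Witt equivalent to an admissible space. If the signatures are all equal, we can take $h'=0$.
\end{lemma}

\begin{proof}
Suppose first that the signatures are equal, and let $a$ be the common positive index. Since $V$ is dense in $V\otimes\R$, there are $a$ vectors of $V$ that span a positive definite subspace of rank $a$ at every place. The orthogonal complement of their span is negative definite, so $h=h_+\perp(-h_-)$.

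In general, fix a place $v_0$. The integers $(\sgn_v(h)-\sgn_{v_0}(h))/2$ are even. As $F^\times$ has elements with arbitrary signs, they are the signatures of a diagonal form $h'$. Now apply the first case to $h\perp(-h')\perp(-h')$.
\end{proof}

The first assertion of the next proposition is well known (see \cite{Pat16a}).

\begin{proposition}\label{prop: necessary}
Let $G_0$ be an absolutely simple adjoint group over a number field $F$, and suppose that $G=\Res_{F/\Q}G_0$ is motivic over $k$. Then $F$ is totally real. If $k=\Q$, the dimension of the symmetric space of $G_0(F_v)$ does not depend on the real place $v$.
\end{proposition}

\begin{proof}
The adjoint representation of $G$ is the Betti realization of a motive $N$ over $k$ with an action of $F$. It has weight $0$, because $G$ has trivial center. Motives admit motivated polarizations \cite{And96}, so conjugation by the Weil operator is a Cartan involution of $G_\R$ \cite[\S2]{Del72}. A complex simple group has no inner Cartan involution, so $F$ is totally real. Moreover, the symmetric space at $v$ has dimension $\sum_{p\text{ odd}}h_v^{p,-p}$, where $h_v^{p,-p}$ are the Hodge numbers of $N_B\otimes_{F,v}\C$.

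If $k=\Q$, the de Rham realization $N_{\mathrm{dR}}$ is an $F$-vector space, filtered by $F$-subspaces. Hence $h_v^{p,-p}=\dim_F\mathrm{gr}^pN_{\mathrm{dR}}$ for every $v$.
\end{proof}

\section{Witt classes of local systems}\label{section: witt}

Let $X$ be an oriented surface of finite type and $\cL$ a local system of $\epsilon$-hermitian spaces on $X$. Let $X^\circ$ be the interior of $X$ minus the singular points of $\cL$, and put
$$
H^1_!(X,\cL)=\operatorname{im}\big(H^1_c(X^\circ,\cL)\rightarrow H^1(X^\circ,\cL)\big).
$$
By Poincar\'e duality this is the quotient of $H^1_c(X^\circ,\cL)$ by the radical of the cup product, so it is a $(-\epsilon)$-hermitian space (see \cite{DW06} for explicit formulas). It does not change if further points are removed. We denote its Witt class by $w(X,\cL)$.

If $T$ is the local monodromy at $p$, put $\drop_p(\cL)=\rk_D(T-1)$. When $X$ is closed of genus $g$ and $\cL$ has no nonzero invariants, the Euler characteristic formula reads
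\begin{equation}\label{equation: euler}
\rk H^1_!(X,\cL)=(2g-2)\rk\cL+\sum_p\drop_p(\cL).
\end{equation}

The following lemma is Novikov's additivity of the signature \cite[\S7]{AS68}, whose proof works in the Witt group.

\begin{lemma}\label{lemma: additivity}
Suppose that $X$ is the union of two subsurfaces $X_1$ and $X_2$ that meet along finitely many circles containing no singular point. Then $w(X,\cL)=w(X_1,\cL)+w(X_2,\cL)$.
\end{lemma}

\begin{proof}
Let $A\subseteq H^1_!(X,\cL)$ be the image of $H^1_c(X_1^\circ,\cL)\perp H^1_c(X_2^\circ,\cL)$. An element of $A^\perp$ restricts to zero on each $X_i^\circ$, by Poincar\'e duality. By the Mayer--Vietoris sequence it is represented by a cocycle supported near the circles, and this support can be pushed into $X_1^\circ$. Hence $A^\perp\subseteq A$, and $A/A^\perp\simeq H^1_!(X_1,\cL)\perp H^1_!(X_2,\cL)$.
\end{proof}

We will use the following description of quadratic twists. Let $B\subset X^\circ$ be a finite set, let $\widetilde X\rightarrow X^\circ$ be a double cover branched at $B$, and let $\chi$ be the associated rank one local system. Poincar\'e duality identifies $H^1_c(X^\circ\setminus B,\cL\otimes\chi)$ with the anti-invariant part of $H_1(\widetilde X,\cL)$, and the cup product with the intersection form, up to a constant in $\Q^\times$.

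Let $\alpha$ be a path that meets $B$ exactly at its ends, and let $x$ be a flat section of $\cL$ along $\alpha$. The difference of the two lifts of $\alpha$, with coefficient $x$, is an anti-invariant cycle $\iota_\alpha(x)$. Near an end of $\alpha$ the two lifts form one smooth curve through the ramification point. Therefore, two ends that leave a point of $B$ in different directions give one transverse crossing on $\widetilde X$. If $X^\circ$ retracts by deformation onto a graph with vertex set $B$, then the cycles attached to the edges span the anti-invariant homology, since they span the anti-invariant $1$-chains of the preimage of the graph.

Let $\cV$ be a skew-hermitian local system with fibre $(V,\psi)$ and local monodromy $T$ at $p$. We denote by $\psi_T$ the hermitian space obtained from the form
$$
(x,y)\longmapsto\psi(Tx,y)-\psi(x,Ty)
$$
by dividing $V$ by the radical. Let $\Delta_p$ be a small disc around $p$, let $p'\neq p$ be an interior point of $\Delta_p$, and let $\chi_p$ be the rank one local system on $X$ that has monodromy $-1$ at $p$ and $p'$ and is trivial outside $\Delta_p$.

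\begin{lemma}\label{lemma: local}
We have $w(\Delta_p,\cV)=0$, and $w(\Delta_p,\cV\otimes\chi_p)=[c\,\psi_T]$ for some $c\in\Q^\times$.
\end{lemma}

\begin{proof}
Any two cycles on an annulus can be made disjoint, which gives the first assertion.

The punctured disc $\Delta_p\setminus\{p\}$ retracts onto a loop $\alpha$ based at $p'$, so the relevant homology is spanned by the $\iota_\alpha(x)$ with $x\in V$. Let $\alpha'$ be a parallel loop that surrounds $\alpha$ and meets it only at $p'$. The four ends at $p'$ lie in a sector, in the following order: start of $\alpha'$, start of $\alpha$, end of $\alpha$, end of $\alpha'$. Choose a lift of this sector, and use it to orient the four corresponding curves on the double cover.

The two curves of $\iota_\alpha(x)$ carry the coefficients $x$ and $\delta Tx$, for a sign $\delta$. Those of $\iota_{\alpha'}(y)$ carry $y$ and $\delta Ty$. The two curves of $\alpha'$ cross those of $\alpha$ with opposite signs. Hence the intersection number is
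$$
\pm\psi(x+\delta Tx,\;y-\delta Ty)=\pm\delta\big(\psi(Tx,y)-\psi(x,Ty)\big).\qedhere
$$
\end{proof}

\begin{proposition}\label{prop: witt}
Let $X$ be closed and connected, let $\Sigma_0$ be a finite set containing the singular points of the skew-hermitian local system $\cV$, and let $s\in\Sigma_0$. Let $\cU$ be an orthogonal local system such that:
\begin{enumerate}[i)]
\item its fibre $U$ is hyperbolic;
\item its local monodromy is a reflection at $s$, and is $\pm1$ at the other points of $\Sigma_0$.
\end{enumerate}
Then $w(X,\cV\otimes\cU)=[c\,\psi_T]$, where $T$ is the local monodromy of $\cV$ at $s$ and $c\in\Q^\times$.
\end{proposition}

Note that nothing is required of the singular points of $\cU$ outside $\Sigma_0$.

\begin{proof}
We first observe that $w(X,\cV\otimes\cU)$ does not change if $\cU$ is modified in the interior of a closed disc $\Delta$ disjoint from $\Sigma_0$. Indeed, $\cV$ is constant on $\Delta$, so that
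$$
H^1_!(\Delta,\cV\otimes\cU)=V\otimes H^1_!(\Delta,\cU).
$$
The second factor is a symplectic $\Q$-vector space. Hence $w(\Delta,\cV\otimes\cU)=0$, whatever $\cU$ is on $\Delta$, and Lemma \ref{lemma: additivity} applies.

Choose an orthogonal basis of $U$, of norms $a_1,\dots,a_u$, such that the reflection at $s$ negates the first vector. Let $\Sigma_-$ be the set of points of $\Sigma_0$ where $\cU$ has monodromy $-1$. Take the discs $\Delta_p$, for $p\in\Sigma_0$, to be disjoint, and put
$$
\chi=\bigotimes_{p\in\Sigma_-}\chi_p,\qquad
\cU'=\big(\langle a_1\rangle\otimes\chi\otimes\chi_s\big)\perp\big(\langle a_2,\dots,a_u\rangle\otimes\chi\big).
$$

We claim that finitely many modifications of the above kind turn $\cU$ into $\cU'$. The two local systems are isometric on sufficiently small punctured discs $\Delta_p'$ around the points $p\in\Sigma_0$. Choose a graph outside the interiors of these discs that contains their boundaries, avoids all singular points, and cuts the rest of $X$ into a single open disc. Fix isometries $\cU\simeq\cU'$ on the $\Delta_p'$ and at the remaining vertices. For each edge not on the boundary of a $\Delta_p'$, cut $\cU$ along a short arc crossing that edge once, and reglue it by an isometry. We choose this isometry so that the identifications at the two ends of the edge extend along it. This creates two new singular points and changes $\cU$ only in a small disc. Once all edges have been treated, $\cU$ and $\cU'$ are isometric outside a closed disc disjoint from $\Sigma_0$, which proves the claim.

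By Lemmas \ref{lemma: additivity} and \ref{lemma: local}, we have $w(X,\cV\otimes\chi\otimes\chi_s)=w(X,\cV\otimes\chi)+[c\,\psi_T]$. Therefore
$$
w(X,\cV\otimes\cU')=[U]\cdot w(X,\cV\otimes\chi)+[a_1c\,\psi_T],
$$
and the first term vanishes because $U$ is hyperbolic.
\end{proof}

\section{Monodromy of quadratic twists}\label{section: monodromy}

\begin{definition}
A local system of $D$-vector spaces with fibre $L$ is \emph{full} if its monodromy group spans $\End_D(L)$ over $\Q$.
\end{definition}

Fullness is preserved by quadratic twists. The next lemma is a weak form of a theorem of Zarhin \cite{Zar90}.

\begin{lemma}\label{lemma: small rank}
Let $\fh\subseteq\End(W)$ be a complex Lie algebra that acts irreducibly on $W$ and is generated by elements of square zero and rank at most $b$. If $\dim W$ is sufficiently large in terms of $b$, then $\fh$ is $\mathfrak{sl}(W)$, $\mathfrak{so}(W)$ or $\mathfrak{sp}(W)$.
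\end{lemma}

\begin{proof}
The algebra $\fh$ is irreducible and traceless, hence semisimple. Suppose that $\fh=\fh_1\oplus\fh_2$ with both ideals nonzero, so that $W=W_1\otimes W_2$. A generator is of the form $N_1\otimes1+1\otimes N_2$ with $N_i$ nilpotent, and its square is zero only if $N_1=0$ or $N_2=0$. Each $\fh_i$ must then contain a nonzero generator, which gives $\dim W_1,\dim W_2\leq b$. We may thus assume that $\fh$ is simple, say of rank $l$.

The closure of a nonzero nilpotent orbit contains the long root vectors, so these have rank at most $b$ on $W$. By the representation theory of $\mathfrak{sl}_2$, the corresponding coroots have rank at most $2b$. Since $l$ of these coroots span the Cartan subalgebra, the nonzero weight spaces have total dimension at most $2bl$. The zero weight space contains no highest weight vector, so it injects into the sum of the weight spaces of the simple roots. Hence $\dim W\leq4bl$.

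If $\dim W$ is large, then $l$ is large and $\fh$ is classical. Its nontrivial irreducible representations, other than the standard one and its dual, then have dimension at least $l(l+1)/2>4bl$.
\end{proof}

For a nonempty finite set $\Omega\subset\C$, let $\cP_n$ be the variety of monic polynomials of degree $n$ with distinct roots outside $\Omega$.

\begin{proposition}\label{prop: monodromy}
Let $\cK$ be a full $\epsilon$-hermitian local system on $\PP^1$ with singular points in $\Omega\cup\{\infty\}$. For $n$ even, the spaces $H_f=H^1_!(\PP^1,\cK\otimes\chi_f)$ form a local system on $\cP_n$. If $n$ is large, the Zariski closure of its monodromy group contains $\SU(H_f)$.
\end{proposition}

\begin{proof}
The surface $\C\setminus\Omega$ retracts onto a wedge of circles. Subdivide it into a graph with $n$ vertices and no loops or multiple edges, and take as base point the polynomial $f$ whose roots are the vertices. For an edge $\alpha$, let $K_\alpha$ be the space of flat sections of $\cK$ along $\alpha$. We have the maps $\iota_\alpha\colon K_\alpha\rightarrow H_f$ of \S\ref{section: witt}, whose images span $H_f$. Let $\iota_\alpha^\dagger$ be the adjoint of $\iota_\alpha$, and put $N_\alpha=\iota_\alpha\iota_\alpha^\dagger$.

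The preimage of $\alpha$ in the curve $y^2=f(x)$ is a circle on which $\cK$ is constant, so $\iota_\alpha^\dagger\iota_\alpha=0$ and $N_\alpha^2=0$. The braid that exchanges the ends of $\alpha$ lifts to the Dehn twist along this circle. By the Picard--Lefschetz formula it acts as $1+cN_\alpha$, with $c\in\Q^\times$. Thus the Lie algebra $\fh$ generated by the $N_\alpha$ lies in the Lie algebra of the Zariski closure of the monodromy group.

We claim that the $N_\alpha$ generate $\End_D(H_f)$ as a $\Q$-algebra. If $\alpha$ and $\beta$ are distinct edges with a common vertex, their circles cross once. So $\iota_\beta^\dagger\iota_\alpha$ is a nonzero rational multiple of the parallel transport $K_\alpha\rightarrow K_\beta$ through that vertex. Now let $\alpha$ and $\beta$ be arbitrary, and consider a path without backtracking from the middle of $\alpha$ to the middle of $\beta$, through the edges $\alpha=\alpha_0,\dots,\alpha_t=\beta$. If $\tau$ is the transport along it, then
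$$
N_{\alpha_t}\cdots N_{\alpha_0}\in\Q^\times\cdot\iota_\beta\,\tau\,\iota_\alpha^\dagger.
$$
Every homotopy class contains such a path, and $\cK$ is full, so these $\tau$ span $\Hom_D(K_\alpha,K_\beta)$. Since $\bigoplus\iota_\alpha$ is surjective and its adjoint is injective, the claim follows.

Consequently the $\fh_\C$-modules $H_{f,\sigma}$ are irreducible and pairwise non-isomorphic. As $\fh_\C$ is traceless on each of them, it is semisimple. The rank of $N_\alpha$ is bounded independently of $n$, while $\dim H_{f,\sigma}$ tends to infinity by \eqref{equation: euler}. By Lemma \ref{lemma: small rank}, the image of $\fh_\C$ in $\End(H_{f,\sigma})$ is $\mathfrak{sl}$, $\mathfrak{so}$ or $\mathfrak{sp}$. If $*$ is trivial on the center, this image preserves the given form, so it is the whole orthogonal or symplectic algebra. Otherwise $H_{f,\sigma}$ is not isomorphic to its dual $H_{f,\overline\sigma}$, so the image is $\mathfrak{sl}$.

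Thus $\fh_\C$ surjects onto each simple factor of $\Lie\SU(H_f)_\C$. If two of these surjections had the same kernel, the corresponding standard representations would be isomorphic or dual to each other, which is not the case. Hence $\fh=\Lie\SU(H_f)$.
\end{proof}

We will pass from an arbitrary curve to $\PP^1$ by means of the following lemma.

\begin{lemma}\label{lemma: pushforward}
Let $\cL$ be a full local system on a connected projective curve $C$, with nontrivial unipotent monodromy at a point $P$. Let $\pi\colon C\rightarrow\PP^1$ have a simple pole at $P$, and suppose that $\cL$ has finite local monodromy at the other poles of $\pi$. Then $\pi_*\cL$ is full.
\end{lemma}

\begin{proof}
The fibre of $\pi_*\cL$ at a point near $\infty$ is a sum $\bigoplus L_i$ over the sheets of $\pi$. Let $L_1$ correspond to the sheet through $P$, and let $R$ be the algebra spanned by the monodromy. A power of the loop around $\infty$ acts on $L_1$ as a nontrivial unipotent element and trivially on the other $L_i$. So $R$ contains a nonzero element of $\End_D(L_1)$, extended by zero. The stabilizer of the first sheet spans $\End_D(L_1)$, which is a simple algebra, so $R$ contains all of $\End_D(L_1)$. As the sheets are permuted transitively, $R$ contains every $\Hom_D(L_i,L_j)$.
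\end{proof}

\section{A family of abelian varieties}\label{section: family}

Fix an order $\cO\subset D$ stable under $*$. An action of $\cO$ on a polarized abelian scheme is always assumed to take $*$ to the Rosati involution. The rational homology of the fibres is then a skew-hermitian local system. Let $h$ be an admissible hermitian space, and put
$$
\rho=2(r_++r_-+r'+1)\geq4.
$$

\begin{proposition}\label{prop: family}
There exist a number field $k$, equal to $\Q$ if $h'=0$, a smooth projective geometrically connected curve $C/k$, a finite closed subset $\Sigma_0\subset C$ containing distinct $k$-points $s,P_0,\dots,P_{2\rho}$, and a polarized abelian scheme $\cA$ over $C\setminus\Sigma_0$ with an action of $\cO$, whose homology $\cV$ satisfies:
\begin{enumerate}[i)]
\item $\cV$ is full of rank $\rho$.
\item The monodromy $T$ at $s$ has $\psi_T\simeq\kappa h$ for some $\kappa\in\Q^\times$. The kernels of $T-1$ and $T+1$ have ranks $r_++2$ and $r_-$, respectively.
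\item The monodromy at each $P_i$ is unipotent, and $\drop_{P_i}(\cV)=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first construct an abelian variety $A$ over $k(t)$ with the local properties $ii)$ and $iii)$, as a product of four factors.

If $\Lambda$ is an $\cO$-lattice in a positive definite hermitian space on which the form is integral, and $E$ is an elliptic curve, then $\Lambda\otimes_\Z E$ is a polarized abelian variety with an action of $\cO$. Its homology is $\Lambda\otimes H_1(E)$, with the product form. Choose such lattices $\Lambda_\pm$ for $h_\pm$, and $\Lambda_1$ for a positive definite space of rank one. Put $t_i=i+2$ and $\lambda(t)=\prod_{i=0}^{2\rho}(t-t_i)$, let $E_t'$ be the quadratic twist of $E_t$ by $t$, and define
$$
A_+=\Lambda_+\otimes E_t,\qquad A_-=\Lambda_-\otimes E_t',\qquad A_1=\Lambda_1\otimes E_{\lambda(t)}.
$$
For $E_t$ at $t=0$, the space $\psi_T$ is a quadratic form $\langle\kappa\rangle$ of dimension one over $\Q$. Changing $T$ to $-T$ changes the sign of $\psi_T$, and $A_1$ has good reduction at $0$. So these three factors contribute $\kappa h_+$, $-\kappa h_-$ and $0$ to $\psi_T$.

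Let $V'$ be the space of $h'$, put $h_0=h'\perp h'$, and let $J(x,y)=(-y,x)$ on $V'\oplus V'$. The form $\psi_0(x,y)=\frac\kappa2h_0(x,Jy)$ is skew-hermitian and $J$-invariant. Decompose $V'\otimes\R$ into a positive and a negative definite $D\otimes\R$-submodule, orthogonal to each other. The complex structure equal to $J$ on one of the two resulting pieces and to $-J$ on the other is polarized by $\psi_0$, for the right choice of piece. This gives a polarized complex abelian variety with an action of $\cO[J]$ and homology $(V'\oplus V',\psi_0)$. The moduli stack of such objects is of finite type over $\Q$, so the same connected component contains one defined over a number field $k\ni\sqrt{-1}$. Let $A_0$ be its twist by $k(t^{1/4})/k(t)$, with the Galois group acting through $\langle J\rangle$ in such a way that the monodromy at $0$ is $J$. It contributes
$$
\psi_0(Jx,y)-\psi_0(x,Jy)=\kappa h_0(x,y).
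$$
If $h'=0$, we omit this factor and take $k=\Q$. The product $A=A_+\times A_-\times A_0\times A_1$ has homology of rank $\rho$, and satisfies $ii)$ at $t=0$ and $iii)$ at $t=t_i$.

We now move this family into general position. Let $\cM$ be the moduli stack over $k$ of abelian varieties with an action of $\cO$ and a polarization, of the same dimension and degree as $A$. Using level $3$ structures, write $\cM=[Y/\Gamma]$ with $Y$ smooth and quasi-projective and $\Gamma$ finite. Embed $\Gamma$ in some $\GL_e$ over $\Q$, and put $Z=(Y\times\GL_e)/\Gamma$. This is a smooth quasi-projective variety and a $\GL_e$-torsor over $\cM$. By Hilbert's Theorem 90, $A$ comes from a point $\gamma\in Z(k(t))$. Replace $Z$ by the connected component containing $\gamma$. It is geometrically connected, because $k$ is algebraically closed in $k(t)$.

Let $(V,\psi)$ be the homology of $A$. By the complex uniformization of $\cM$ \cite{Shi63} and the connectedness of $\GL_e$, the monodromy group of the universal family over $Z$ is an arithmetic subgroup of $\Un(\psi)$. Since $\rho\geq4$, the group $\SU(\psi)$ is almost $\Q$-simple, and its representations $V_\sigma$ are irreducible and pairwise non-isomorphic. It is not compact over $\R$, as the homology of $A_1$ is isotropic. By Borel's density theorem \cite{Bor66} and Burnside's theorem, the monodromy group spans $\End_D(V)$.

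Let $W=Z\times(\PP^1\setminus\{0,t_0,\dots,t_{2\rho}\})$. By resolution of singularities, $W$ has a smooth projective compactification over $k$ whose boundary is a strict normal crossings divisor. After blowing up points of the boundary, we may assume that the closure of the graph of $\gamma$ is a smooth curve meeting the boundary transversally, at smooth points of the boundary. This curve is the $t$-line. Its points $s,P_0,\dots,P_{2\rho}$ above $0,t_0,\dots,t_{2\rho}$ are $k$-rational and lie on the boundary.

Let $C$ be a curve cut out by general hypersurfaces of large degree, defined over $k$ and passing through these points, and let $\Sigma_0=C\setminus W$. By Bertini's theorem, each successive section is transverse to all strata. So $C$ is smooth and geometrically connected, and $\pi_1(C\setminus\Sigma_0)\rightarrow\pi_1(W)$ is surjective by the Lefschetz theorem for quasi-projective varieties \cite[Part II, \S5.1]{GM88}. The pullback $\cA$ of the universal family therefore satisfies $i)$. At $s$ and at each $P_i$, a small loop in $C$ and a small loop in the graph of $\gamma$ are meridians of the same boundary component. They have conjugate monodromy, which gives $ii)$ and $iii)$.
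\end{proof}

\section{Construction of the motives}\label{section: motives}

We keep the notation of Proposition \ref{prop: family}. Choose $\varphi\in k(C)$ with a simple zero at $s$ and with value $2$ at the other points of $\Sigma_0$. We define two local systems on $C$, of ranks $2$ and $4$, by their fibres
$$
\cU_2=H^1(E_\varphi),\qquad \cU_4=H^1(E_{2+\sqrt\varphi})\otimes H^1(E_{2-\sqrt\varphi}).
$$
The second is descended from the double cover defined by $\sqrt\varphi$ by exchanging the factors; in other words, it is a tensor induction. Let $\Sigma=\Sigma_0\cup\varphi^{-1}\{0,1,4,\infty\}$, which contains all their singular points.

\begin{lemma}\label{lemma: auxiliary}
For $u=2,4$, the local system $\cU_u$ has trivial monodromy at the points of $\Sigma_0\setminus\{s\}$, and $\cV\otimes\cU_u$ is full. Moreover, $\cU_2$ is symplectic, and $\cU_4$ is orthogonal, with hyperbolic fibre and with a reflection as its monodromy at $s$.
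\end{lemma}

\begin{proof}
The elliptic curves involved are smooth where $\varphi=2$. A tensor product of two symplectic planes is hyperbolic. The monodromy of $\cU_4$ at $s$ exchanges the factors of $H^1(E_2)^{\otimes2}$, so its $(-1)$-eigenspace is the line $\wedge^2H^1(E_2)$.

The Zariski closure of the monodromy group of $\cU_2$ is $\SL_2$. That of $\cU_4$ contains the image of $\SL_2\times\SL_2$, since $E_{2+z}$ and $E_{2-z}$ degenerate at different finite values of $z$, and the monodromy at $s$ exchanges the two factors. The normal subgroup of $\pi_1(C\setminus\Sigma)$ generated by the loops around $\varphi^{-1}(1)$ acts trivially on $V$, and its image in $\GL(U)$ contains a nontrivial unipotent element. The Zariski closure of this image therefore contains $\SL_2$, or the image of $\SL_2\times\SL_2$, so the image spans $\End(U)$. Hence the algebra spanned by the monodromy of $\cV\otimes\cU_u$ contains $1\otimes\End(U)$. As $\cV$ is full, it is $\End_D(V)\otimes\End(U)$.
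\end{proof}

\begin{lemma}\label{lemma: parity}
The rank $R_u$ of $H^1_!(C,\cV\otimes\cU_u)$ satisfies $R_4\equiv\rk h+2r_+\pmod4$.
\end{lemma}

\begin{proof}
We apply \eqref{equation: euler}. Its first term and the contributions of $\Sigma_0\setminus\{s\}$ are divisible by $4$. An orthogonal transformation $\tau$ has determinant $(-1)^{\rk(\tau-1)}$, so $\sum_p\drop_p(\cU_4)$ is even. Since $\drop_s(\cU_4)=1$, the points outside $\Sigma_0$ contribute an odd multiple of the even number $\rho$. Finally, by Proposition \ref{prop: family}, the drop at $s$ is $4\rho-3(r_++2)-r_-$. Thus
$$
R_4\equiv\rho+r_++2-r_-\equiv3r_++r_-+2r'\pmod 4.\qedhere
$$
\end{proof}

Let $g\in k(C)^\times$. We next recall why $H^1_!(C,\cV\otimes\cU_u\otimes\chi_g)$ is the realization of a motive.

\begin{lemma}\label{lemma: motive}
There is a motive $M_g$ over $k$, of weight $3$ if $u=2$ and of weight $4$ if $u=4$, with an action of $D$ and a pairing with values in a Tate motive, whose Betti realization is $H^1_!(C,\cV\otimes\cU_u\otimes\chi_g)$ with its form.
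\end{lemma}

\begin{proof}
We treat $u=4$; for $u=2$ one uses a single elliptic factor. Let $C'$ be the \'etale $(\Z/2)^2$-cover defined by $\sqrt\varphi$ and $\sqrt g$ over the complement in $C$ of $\Sigma$ and of the zeros and poles of $g$. Consider the smooth variety
$$
\cX=\cA_{C'}\times_{C'}E_{2+\sqrt\varphi}\times_{C'}E_{2-\sqrt\varphi}.
$$
Choose a smooth projective compactification $\overline\cX$ with strict normal crossings boundary $\bigcup B_j$. By \cite[\S8.2]{Del74}, the image $H^4_!(\cX)$ of $H^4_c(\cX)$ in $H^4(\cX)$ is the quotient of the kernel of $H^4(\overline\cX)\rightarrow\bigoplus H^4(B_j)$ by its intersection with the image of the Gysin maps. Since motives form an abelian category, $H^4_!(\cX)$ is a motive over $k$. A finite endomorphism of $\cX$ acts on it through the closure of its graph.

By the Leray spectral sequence, the part of $H^4_!(\cX)$ on which multiplication by $2$ on each of the three factors acts as $2$ is $H^1_!$ of $C'$ with coefficients in the tensor product of the three relative $H^1$. The polarization identifies the first of these with $\cV(-1)$. The group $(\Z/2)^2$ acts on $\cX$, with $\sqrt\varphi\mapsto-\sqrt\varphi$ exchanging the elliptic factors, and $M_g$ is one of its eigenspaces. The nonzero elements of $\cO$ are isogenies of $\cA$, and letting $d$ act by pullback along $d^*$ gives the action of $D$. Up to a rational factor, the form is $\int x\cup y\cup\eta^{a-1}$, where $a$ is the relative dimension of $\cA$ and $\eta$ is the class of a line bundle inducing twice the polarization. This is a morphism of motives.
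\end{proof}

\begin{theorem}\label{theorem: motives}
Let $D$ be a division algebra with a positive involution, and let $h$ be an admissible hermitian space over $D$.
\begin{enumerate}[i)]
\item There is a number field $k$, equal to $\Q$ if $h'=0$, with the following property. For every sufficiently large $m\equiv r_+\pmod2$, there is a motive $M$ over $k$ of weight $0$, with an action of $D$, such that $M_B\simeq h\perp\Hy^m$ and
$$
\SU(h\perp\Hy^m)\subseteq\Gmot(M)\subseteq\Un(h\perp\Hy^m).
$$
\item Let $F$ be a totally real field. For every sufficiently large $m$, there is a motive $M$ over $\Q$ of weight $3$ such that
$$
\Res_{F/\Q}\Sp_{2m}\subseteq\Gmot(M)\subseteq\Res_{F/\Q}\GSp_{2m}.
$$
\end{enumerate}
In both cases, given a prime $\ell$, one can choose $M$ so that the Zariski closure of the image of its $\ell$-adic Galois representation contains the smaller of the two groups.
\end{theorem}

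\begin{proof}
We take $u=4$ for $i)$. For $ii)$ we take $u=2$, $D=F$ and $h=\langle1\rangle$, so that $k=\Q$. Choose $\pi\in k(C)$ with a simple pole at $P_0$ and no other pole in $\Sigma$.

Let $0\leq j<2\rho$. By the Riemann--Roch and Bertini theorems, there is an $N_0$ such that for every $N\geq N_0$ some $f_0\in k(C)$ has divisor
$$
-2Ns+P_1+\dots+P_j+Q,
$$
where $Q$ is reduced of degree $2N-j$ and disjoint from $\Sigma$. By Lemmas \ref{lemma: auxiliary} and \ref{lemma: pushforward}, the local system $\cK=\pi_*(\cV\otimes\cU_u\otimes\chi_{f_0})$ is full. Let $\Omega$ consist of the finite branch values of $\pi$ and the finite points of $\pi(\Sigma\cup Q)$. The corresponding variety $\cP_n$ is an open subset of affine space over $k$. For $n$ even and $f\in\cP_n$, put $g=f_0\cdot(f\circ\pi)$. Then
$$
H_f=H^1_!(\PP^1,\cK\otimes\chi_f)=H^1_!(C,\cV\otimes\cU_u\otimes\chi_g).
$$

We first compute the rank. Twisting by $\chi_g$ raises the drop from $u$ to $u\rho$ at $P_1,\dots,P_j$. It also creates $2N-j+n\deg\pi$ singular points of drop $u\rho$, and changes nothing else. By \eqref{equation: euler},
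\begin{equation}\label{equation: rank}
\rk H_f=R_u-uj+u\rho\,(2N+n\deg\pi).
\end{equation}
Let $(j,N)$ run over the finitely many pairs with $0\leq j<2\rho$ and $N_0\leq N<N_0+\deg\pi$, and fix one $f_0$ for each. Let $n$ run over the even integers that are large enough for Proposition \ref{prop: monodromy} to apply to all the resulting $\cK$. Then \eqref{equation: rank} takes every sufficiently large value congruent to $R_u$ modulo $u$.

If $u=2$, then $H_f$ is a symplectic space over $F$, so we obtain every large even dimension. If $u=4$, then by Lemma \ref{lemma: parity} we obtain the rank $\rk h+2m$ for every large $m\equiv r_+\pmod2$. In this case $\cU_4\otimes\chi_g$ satisfies the hypotheses of Proposition \ref{prop: witt}, because $g$ has even order at $s$. Together with Proposition \ref{prop: family}, this gives $[H_f]=[c\,h]$ for some $c\in\Q^\times$. After dividing the form by $c$, we have $H_f\simeq h\perp\Hy^m$.

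It remains to choose $f$. The $\ell$-adic realizations of the motives $M_g$ of Lemma \ref{lemma: motive} are the fibres of a lisse sheaf on $\cP_n$. The image of the arithmetic fundamental group of $\cP_n$ is a compact $\ell$-adic Lie group that contains the topological monodromy group. By Serre's form of Hilbert's irreducibility theorem \cite[\S10.6]{Ser97}, for $f\in\cP_n(k)$ outside a thin set the Galois representation of $M_g$ has this same image. By Proposition \ref{prop: monodromy}, its Zariski closure contains $\SU(H_f)_{\Q_\ell}$. The Galois representation factors through $\Gmot(M_g)(\Q_\ell)$, so $\SU(H_f)\subseteq\Gmot(M_g)$. On the other hand, $\Gmot(M_g)$ commutes with $D$ and respects the pairing. We take $M=M_g$ in $ii)$. In $i)$ we take the Tate twist $M=M_g(2)$, which does not affect derived groups.
\end{proof}

We can now complete the proof of the result stated in the introduction.

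\begin{proof}[Proof of the Main Theorem]
Multiplying $h$ by an element of $F^\times$ does not change $G_m$. As the signatures of $h$ are odd, we may assume that they are all congruent to $1$ modulo $4$. If they agree up to sign, they are then equal. By Lemma \ref{lemma: admissible}, and after shifting $m$, we may assume that $h$ is admissible, with $h'=0$ when the signatures are equal.

Since $r_++r_-$ is odd, every $m$ is congruent to $r_+$ or to $r_-$ modulo $2$. Apply Theorem \ref{theorem: motives} to $h$ in the first case and to $-h$ in the second. We obtain a motive $M$ whose group lies between $\SU(h\perp\Hy^m)$ and $\Un(h\perp\Hy^m)$. The Lie algebra of the smaller group is stable under the larger one, so it defines a submotive of $M\otimes M^\vee$. For the three kinds of algebra $D$, the larger group is generated by the smaller one and its own center; when $D=F$, this uses that the rank is odd. Hence the motivic Galois group of this submotive is exactly $G_m$. This proves $i)$ and the sufficiency in $ii)$. The same argument deduces $iii)$ from part $ii)$ of Theorem \ref{theorem: motives}.

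Finally, if $h\perp\Hy^m$ has indices $(a_v,b_v)$ at $v$, the symmetric space at $v$ has dimension $[D:F]\,a_vb_v$. If $G_m$ is motivic over $\Q$, this does not depend on $v$, by Proposition \ref{prop: necessary}. Neither does $a_v+b_v$, so $|a_v-b_v|$ is constant.
\end{proof}

For quadratic forms of even dimension, we obtain the analogous existence statement for the identity component.

\begin{corollary}
Let $q$ be a nonzero quadratic space of even dimension over a totally real field $F$, and let $G_m=\Res_{F/\Q}\SO(q\perp\Hy^m)$. If $m$ is sufficiently large and $G_m$ has a compact maximal torus over $\R$, then $G_m$ is the identity component of the motivic Galois group of a motive over a number field. If moreover $|\sgn_v(q)|$ does not depend on $v$, this number field can be taken to be $\Q$.
\end{corollary}

\begin{proof}
The torus exists exactly when both indices of $q\perp\Hy^m$ are even at every place, and this is unaffected by scaling $q$. The signatures are then congruent modulo $4$, and in the last case we may scale $q$ so that they are equal. By Lemma \ref{lemma: admissible} we may assume that $q$ is admissible. The positive index of $q\perp\Hy^m$ is then congruent to $r_++m$ modulo $2$, so $m\equiv r_+\pmod2$ and Theorem \ref{theorem: motives} applies.
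\end{proof}

\begin{example}
Let $F=\Q(\sqrt2)$ and $q=\langle1,1,\sqrt2\rangle$. The group $\Res_{F/\Q}\SO(q\perp\Hy^m)$ has real points $\SO(m+3,m)\times\SO(m+2,m+1)$. For large $m$ it is motivic over a number field, although it is not a quotient of the Mumford--Tate group of any abelian variety. By Proposition \ref{prop: necessary}, it is not motivic over $\Q$ for any $m$. If we replace $\sqrt2$ by the totally positive number $2+\sqrt2$, the group is motivic over $\Q$ for all large $m$.
\end{example}

\end{document}
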